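\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\U}{\mathcal{U}}

\begin{document}

\begin{center}
{\bf\Large On uniqueness of positive solutions to Schr\"odinger equations involving the Laplace and the $1$-Laplace operators}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove two uniqueness results that hold for every value of the semiclassical parameter and need no bound on the energy or the Morse index. For integer $p\ge2$, the equation $-\epsilon^2\Delta u+Vu=u^p$ in $\R^N$ has at most one positive decaying solution when $V$ belongs to a wide class of even convex potentials. These need not be radial, separable, or symmetric in any hyperplane. The proof represents a solution as a Gibbs measure on a regular tree and uses the logarithmic Brunn--Minkowski inequality. For the corresponding $1$-Laplace equation, with constant or convex radial potential, we classify all nonnegative solutions that are stationary under inner variations: they are built from characteristic functions of balls.
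\end{abstract}

\section{Introduction and main results}

Standing waves of the focusing nonlinear Schr\"odinger equation in an external potential $V$ lead to the problem
$$
-\epsilon^2\Delta u+V(x)u=u^p,\quad u>0\ \mbox{ in }\R^N,\qquad u(x)\to0\ \mbox{ as }|x|\to\infty.\eqno{(S)_\epsilon}
$$
Its semiclassical theory began with Floer and Weinstein \cite{FW}. Rabinowitz \cite{Rab} found a mountain pass solution, for every $\epsilon$ if $V$ is coercive and for small $\epsilon$ if $\liminf_{|x|\to\infty}V>\inf V>0$. Wang \cite{Wang} showed that this solution concentrates at a minimum of $V$, and del Pino and Felmer \cite{DF} localized the construction. Alves and Pimenta \cite{AP} extended the theorems of Rabinowitz and Wang to a class of problems whose model is
$$
-\epsilon\Delta_1u+V(x)\frac{u}{|u|}=|u|^{q-2}u\ \mbox{ in }\R^N,\qquad u\in BV(\R^N),\eqno{(P)_\epsilon}
$$
with $N\ge2$ and $1<q<1^*=N/(N-1)$.

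These results do not say whether the variational solution is the only positive one. For $(S)_\epsilon$ with constant $V$, uniqueness up to translations is due to Kwong \cite{Kw}. For certain radial potentials it follows from moving planes \cite{GNN} and ordinary differential equations \cite{KT,BO,SW}. For nonradial potentials there are results on concentrating solutions with $\epsilon$ small, such as \cite{Gr}. When $N\ge2$ and $V$ is not radial, we know of no published uniqueness theorem valid for all $\epsilon$. The related Dirichlet problem in convex domains has only recently been settled in the plane \cite{CLPZZ,BCDT}. For $(P)_\epsilon$ we know of no classification even when $V$ is constant.

We shall use the following conditions on the potential.
\begin{itemize}
\item[$(V_1)$] $V$ is convex, coercive, of polynomial growth, and $V_0:=\min V>0$.
\item[$(V_2)$] $V=c_0+\sum_{j=1}^mU_j^{a_j}$, where $c_0>0$, $a_j\ge1$, and each $U_j\ge0$ is even, convex, and satisfies $U_j(\lambda x)\le\lambda U_j(x)$ for $\lambda\ge1$.
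\item[$(V_3)$] $V(x)=G(|x|^2/2)$, where $G\in C^1([0,\infty))$, $G(0)>0$ and $sG'(s)$ is nondecreasing.
\end{itemize}
Condition $(V_2)$ holds for $1+\|x\|^a$ with any norm and any $a\ge1$. It also holds for a positive constant plus any finite sum of even, convex, homogeneous functions, such as $1+\langle Ax,x\rangle+\sum_k(\xi_k\cdot x)^4$ with $A>0$. On a given ball, every even convex function agrees, up to an additive constant, with a potential satisfying $(V_1)$--$(V_2)$.

For $(P)_\epsilon$ put $f(s)=|s|^{q-2}s$ and
$$
\|w\|_\epsilon=\epsilon\int|Dw|+\int V|w|\,dx,\qquad I_\epsilon(w)=\|w\|_\epsilon-\frac1q\int|w|^qdx .
$$
As in \cite{AP}, a function $u$ with $\|u\|_\epsilon<\infty$ is a \emph{solution} if
\begin{equation}\label{sol}
\|w\|_\epsilon-\|u\|_\epsilon\ge\int f(u)(w-u)\,dx\quad\mbox{whenever }w\in BV(\R^N),\ \|w\|_\epsilon<\infty.
\end{equation}
This notion is too weak for uniqueness: every ball supports such a solution (Proposition \ref{flex}). Following the approach of Milbers and Schuricht \cite{MS} to the eigenvalue problem, we call a solution \emph{stationary} if, in addition,
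$$
\frac{d}{ds}\Big|_{s=0}I_\epsilon\big(u\circ(\mathrm{id}+s\xi)^{-1}\big)=0\quad\mbox{for all }\xi\in C_c^\infty(\R^N,\R^N).
$$
Ground states are stationary, because they minimize $\|w\|_\epsilon/|w|_q$.

The obstacles, and the way we meet them, are the following.
\begin{itemize}
\item An even potential may have no hyperplane of symmetry, so neither moving planes nor ordinary differential equations apply. We encode a solution of $(S)_\epsilon$ as a random labelling of a regular tree, with positions on the vertices and lengths on the edges.
\item The energy is not convex. On the tree there is convexity in the positions when the lengths are fixed, and in the logarithms of the lengths when the positions are integrated out.
\item The boundary of a large subtree is not negligible. We therefore work only with couplings that are invariant under all automorphisms.
\item Different level sets of a solution of $(P)_\epsilon$ may share part of their boundaries. We give each level set its own velocity, in a way that respects their order.
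\end{itemize}

Our results are the following.

\begin{theorem}\label{T1}
Let $N\ge1$, let $p\ge2$ be an integer and let $V$ satisfy $(V_1)$--$(V_2)$. For every $\epsilon>0$, problem $(S)_\epsilon$ has at most one solution $u\in C^2(\R^N)$. If $(N-2)p<N+2$, it has exactly one.
\end{theorem}

This covers the cubic equation in dimensions two and three. The first half of the proof needs only convexity, and gives a symmetry theorem.

\begin{theorem}\label{T2}
Let $p\ge2$ be an integer and let $V$ satisfy $(V_1)$. Every solution of $(S)_\epsilon$ is invariant under every isometry of $\R^N$ that preserves $V$.
\end{theorem}

For radial $V$, write $V(\rho)$ for its value on $\partial B_\rho(0)$ and $\overline V(\rho)$ for its mean over $B_\rho(0)$.

\begin{theorem}\label{T3}
Let $V$ satisfy $(V_3)$ and let $\epsilon>0$. There is a unique pair $\rho,\beta>0$ such that
\begin{equation}\label{rb}
\beta^{q-1}=\frac{\epsilon N}{\rho}+\overline V(\rho)=q\Big(\frac{\epsilon(N-1)}{\rho}+V(\rho)\Big),
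\end{equation}
and $\beta\chi_{B_\rho(0)}$ is a stationary solution of $(P)_\epsilon$.
\begin{itemize}
\item[(a)] If $G'>0$ on $(0,\infty)$, it is the only nontrivial nonnegative stationary solution.
\item[(b)] If $V$ is constant, every nontrivial nonnegative stationary solution is a finite sum of its translates, with disjoint closed supports.
\end{itemize}
\end{theorem}

We do not treat noninteger $p$ or general convex potentials in Theorem \ref{T1}, nor nonradial potentials in Theorem \ref{T3}. Theorem \ref{T1} uses the logarithmic Brunn--Minkowski inequality, conjectured in \cite{BLYZ} and proved in the recent preprint \cite{OAI}. Theorems \ref{T2} and \ref{T3} do not use it.

Several ideas come from earlier work. Branching representations of equations with polynomial nonlinearities are classical \cite{McK}. Funaki and Spohn \cite{FS} coupled Langevin dynamics to prove uniqueness of invariant Gibbs measures with convex interactions. Lemma \ref{convex} is a form of the (B)-theorem of Cordero-Erausquin, Fradelizi and Maurey \cite{CFM}, whose link with the logarithmic Brunn--Minkowski inequality is due to Saroglou \cite{Sar}. Deforming all level sets at once goes back to Brock \cite{Br}. The auxiliary function in Lemma \ref{HS} is the square root of Weinberger's \cite{We}, and that lemma is related to the estimates of \cite{DMSV}.

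Section 2 collects the tools. Section 3 proves Theorems \ref{T1} and \ref{T2}, and Section 4 proves Theorem \ref{T3}.

\section{Preliminary results}

The change of variable $v(x)=u(\epsilon x)$ replaces $\epsilon$ by $1$ and $V$ by $V(\epsilon\,\cdot)$. It preserves $(V_1)$--$(V_3)$, so from now on $\epsilon=1$.

\subsection{Results from the literature}

Let $T$ be the regular tree of degree $d=p+1$, with a fixed vertex $o$. A random marking of its vertices and edges, with marks in a Polish space, is \emph{invariant} if its law is preserved by all automorphisms of $T$.

\begin{itemize}
\item[(A)] Marginals of log-concave functions are log-concave (Pr\'ekopa; see \cite{BL}). Let $f_0,f_1,h$ be positive, continuous and integrable on $\R^k$, with $h(\frac{a+b}2)^2\ge f_0(a)f_1(b)$ for all $a,b$ and $(\int h)^2=\int f_0\int f_1$. Then $f_1(\cdot+\zeta)=cf_0$ for some $\zeta\in\R^k$ and $c>0$ (Dubuc \cite{Du}).
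\item[(B)] \cite{OAI} If $C_0,C_1\subset\R^k$ are origin-symmetric convex bodies with support functions $h_0,h_1$, and $0\le\lambda\le1$, then
$$
\big|\{z:\ z\cdot\xi\le h_0(\xi)^{1-\lambda}h_1(\xi)^\lambda\ \mbox{ for all }\xi\}\big|\ge|C_0|^{1-\lambda}|C_1|^\lambda .
$$
\item[(C)] Every invariant marking of $T$ is the local limit of finite marked graphs. This means that, for each $R$, the marked ball of radius $R$ about a uniformly chosen vertex converges in law to the marked ball about $o$ (\cite{Bo}; \cite[Section 5]{BLS}). Conversely, a local limit of random finite marked graphs whose underlying graph is $T$ is unimodular, and so is represented by an invariant marking \cite[Theorem 3.2]{AL}.
\end{itemize}

\subsection{The heat kernel}

Assume $(V_1)$ and let $K_t(x,y)$ be the heat kernel of $-\Delta+V$. It is positive, symmetric, of class $C^2$ in $x$ and smooth in $t$. By the Feynman--Kac formula, $K_t=e^{-\W_t}$, where
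$$
\W_t(x,y)=\frac N2\log(4\pi t)+\frac{|x-y|^2}{4t}+\U_t(x,y),\qquad \U_t=-\log\E e^{-A},
$$
$$
A=t\int_0^1V\big((1-s)x+sy+\sqrt t\,\omega_s\big)ds .
$$
Here $\omega$ is the Brownian bridge on $[0,1]$ with generator $\Delta$.

\begin{lemma}\label{kernel}
There are constants $c,C,\kappa>0$ such that:
\begin{itemize}
\item[(a)] $\U_t\ge V_0t$ is convex on $\R^{2N}$, and $\U_t+|\nabla\U_t|+|t\partial_t\U_t|\le C(1+t+|x|+|y|)^\kappa$;
\item[(b)] $\U_t(x,y)\ge ct|x+y|-C(1+t)^3$;
\item[(c)] $\W_t$ is strictly convex on $\R^{2N}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Convexity follows from (A), applied to Riemann sums for $A$. Jensen's inequality gives $\U_t\le\E A$, and hence the bound on $\U_t$. By convexity, $|\nabla\U_t|$ is at most the supremum of $\U_t$ over a surrounding unit ball. Next, $|t\partial_tA|$ is bounded by a polynomial in $t,|x|,|y|,\|\omega\|_\infty$, and $t\partial_t\U_t$ is its mean under the density $e^{\U_t-A}\le e^{\U_t}$. As $\|\omega\|_\infty$ has Gaussian tails, its $k$-th moment under this density is at most $C_k(1+\U_t)^k$.

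(b) We have $V(z)\ge2c\,\xi\cdot z-C$ for all unit vectors $\xi$. Take $\xi$ in the direction of $x+y$ and compute the Gaussian exponential moment.

(c) Suppose that $\W_t$ is affine on the segment from $(x,y)$ to $(x+\xi,y+\eta)$. Let $\tau=t/3$ and
$$
F_s(z,z')=K_\tau(x+s\xi,z)\,K_\tau(z,z')\,K_\tau(z',y+s\eta).
$$
This is log-concave in $(s,z,z')$, and $\int F_s=K_t(x+s\xi,y+s\eta)$. By (A), $F_1(z+\zeta,z'+\zeta')=cF_0(z,z')$ for some $\zeta,\zeta',c$. Then $F_{1/2}(z+\zeta/2,z'+\zeta'/2)\ge\sqrt c\,F_0(z,z')$, and equality holds everywhere because the integrals agree.

So each convex term in $-\log F$ satisfies the midpoint inequality with equality. The three quadratic terms give $\xi=\zeta=\zeta'=\eta$. The middle factor then shows that $k\mapsto\U_\tau(k\xi/2,k\xi/2)$ is affine on $\mathbb Z$. By (b), $\xi=0$.
\end{proof}

In particular, $K_t(x,y)\le Ce^{-c(|x|+|y|)}$, with constants that are locally uniform in $t>0$.

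\section{Symmetry and uniqueness for the Laplace operator}

Throughout this section $(V_1)$ holds. For an edge $e=vw$ we write $x_e=(x_v,x_w)$.

\subsection{Solutions as Gibbs fields}

Let $u$ solve $(S)_1$. By the maximum principle, $u$ decays exponentially and
\begin{equation}\label{int}
u(x)=\int_0^\infty\!\!\int_{\R^N}K_t(x,y)\,u^p(y)\,dy\,dt .
\end{equation}
We use this to define random \emph{positions} $x_v\in\R^N$ and \emph{lengths} $t_e>0$ on $T$. Choose $x_o$ with density proportional to $u^d$. Then proceed away from $o$. Given $x_v=x$, choose $(t_{vw},x_w)$ independently for the children $w$ of $v$, with the probability density $K_t(x,y)u^p(y)/u(x)$.

\begin{lemma}\label{field}
The marking $(t,x)$ is invariant and has the following properties.
\begin{itemize}
\item[(a)] Given all the other variables, $x_v$ has density proportional to $\prod_{e\ni v}K_{t_e}(x_e)$.
\item[(b)] Given $x$, the lengths are independent, and $t_e$ has density proportional to $t\mapsto K_t(x_e)$.
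\item[(c)] For $e=vw$, the variables $|x_v|$, $t_e$ and $|x_v-x_w|^2/t_e$ have all moments, and $t_e$ has a bounded density.
\item[(d)] The $R$ edges of a given path starting at $o$ all have length at most $s$ with probability at most $(Cs)^R$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a finite subtree that contains $o$ and whose vertices have degree $1$ or $d$. The joint density of its marks is
$$
\Big(\int u^d\Big)^{-1}\prod_eK_{t_e}(x_e)\prod_{v\ \mathrm{leaf}}u^p(x_v).
$$
This expression does not involve $o$, which gives invariance. It also gives (a) and (b). On a single edge the density is at most $Cu^p(x)\,t^{-N/2}e^{-|x-y|^2/4t}e^{-V_0t}$, which gives (c).

By \eqref{int} and the semigroup law, $\int K_t(x,y)u(y)\,dy\le u(x)$. Hence at each step of the construction the conditional density of the new length is at most $|u|_\infty^{p-1}$. This gives (d).
\end{proof}

An \emph{environment} will be either the family of lengths $t$ of a solution, or an invariant coupling $(t,t')$ of the lengths of two solutions. A \emph{Gibbs field} over it, for the lengths $t$, is a family $(x_v)$ such that:
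\begin{itemize}
\item it is invariant jointly with the environment;
\item it satisfies (a) of Lemma \ref{field}, where the conditioning includes the whole environment;
\item $|x_v|$ and $|x_v-x_w|^2/t_{vw}$ have all moments.
\end{itemize}

We shall use the following observation twice. Let
$$
dZ=-Y\,ds+\sqrt2\,dB,\qquad dZ'=-Y'ds+\sqrt2\,dB,
$$
with the same Brownian motion $B$. Assume that $Y,Y'$ are continuous in $s$ and bounded in $L^{3/2}$, and that $Z,Z'$ are bounded in $L^6$. The derivative of $|Z-Z'|^2$ is $-2\langle Y-Y',Z-Z'\rangle$, which is continuous and uniformly integrable. Therefore
\begin{equation}\label{sync}
\E|Z_s-Z'_s|^2\ge\E|Z_0-Z'_0|^2\ \ \forall s>0\quad\Longrightarrow\quad\E\langle Y_0-Y'_0,Z_0-Z'_0\rangle\le0 .
\end{equation}

\begin{proposition}\label{gibbs}
The joint law of a Gibbs field and its environment is determined by the law of the environment.
\end{proposition}

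\begin{proof}
Let $x$ and $x'$ be Gibbs fields over environments with the same law. Consider their invariant couplings in which the environments coincide. The conditionally independent coupling is one of them, and they form a weakly compact set. Choose one that minimizes $\E|x_o-x'_o|^2$.

The tree is bipartite. Select one of its two classes of vertices by an independent fair coin. Freeze the other class, and at each selected vertex $v$ run
$$
dx_v=-Y_v\,ds+\sqrt2\,dB_v,\qquad Y_v=\nabla_{x_v}\sum_{e\ni v}\W_{t_e}(x_e),
$$
with independent Brownian motions $B_v$. Do the same for $x'$, with the same $B_v$. These diffusions have convex coercive potentials. They do not explode, and they preserve the conditional laws in Lemma \ref{field}(a). The selected positions are conditionally independent given the frozen ones and the environment. So at every time we again have an invariant coupling of the same two laws.

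By Lemma \ref{kernel}(a), $|Y_v|$ is bounded by a polynomial in the adjacent marks plus $\sum_w|x_v-x_w|/t_{vw}$. Since $t_e^{-1/2}\in L^r$ for $r<2$, we have $Y_v\in L^{3/2}$. Minimality and \eqref{sync} now give, for $e\ni o$,
$$
0\ge\E\langle Y_o-Y'_o,x_o-x'_o\rangle=\frac d2\,\E\big\langle\nabla\W_{t_e}(x_e)-\nabla\W_{t_e}(x'_e),\,x_e-x'_e\big\rangle .
$$
The equality holds because automorphisms permute the edges at $o$ and can reverse $e$. By Lemma \ref{kernel}(c), $x_e=x'_e$ almost surely, and hence $x=x'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $g$ be an isometry with $V\circ g=V$. Then $K_t(gx,gy)=K_t(x,y)$. So $(x_v)$ and $(g^{-1}x_v)$ are Gibbs fields over the same lengths, and they have the same law. The density of $x_o$ is proportional to $u^d$, so $u\circ g=u$.
\end{proof}

\subsection{Convexity with respect to the lengths}

From now on $(V_2)$ also holds. Let $\Gamma$ be a finite simple graph without isolated vertices, with lengths $t_e=e^{\theta_e}$. Put
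$$
Z_\Gamma(\theta)=\int\prod_eK_{t_e}(x_e)\prod_vdx_v .
$$
Let $\mu_{\Gamma,t}$ be the probability measure obtained by normalizing the integrand.

\begin{lemma}\label{convex}
The function $\Psi_\Gamma(\theta)=-\log Z_\Gamma(\theta)-c_0\sum_ee^{\theta_e}$ is convex.
\end{lemma}

\begin{proof}
The kernel $e^{c_0t}K_t(x,y)$ is the limit, as $M\to\infty$, of
$$
\Big(\frac{M}{4\pi t}\Big)^{NM/2}\int\exp\Big(-\sum_{i=1}^M\Big[\frac{M|z_i-z_{i-1}|^2}{4t}+\frac tM\sum_jU_j(z_i)^{a_j}\Big]\Big)dz_1\cdots dz_{M-1},
$$
where $z_0=x$ and $z_M=y$. As in Lemma \ref{kernel}(b), for fixed $t$ these functions are bounded by $Ce^{-c(|x|+|y|)}$ uniformly in $M$. The prefactor is log-affine in $\theta$. So it suffices to prove that
$$
J(\theta)=\int_{\R^k}\exp\Big(-\sum_ie^{\ell_i(\theta)}\phi_i(z)\Big)dz
$$
is log-concave. Here the $\ell_i$ are affine, $\sum_i\phi_i$ is coercive, and each $\phi_i$ has the form $U^a$ with $U$ and $a$ as in $(V_2)$.

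Let $b+\xi\cdot z$ be a supporting affine function of such a $U$ at $z_0$. The inequality $U(\lambda z_0)\le\lambda U(z_0)$ gives $\xi\cdot z_0\le U(z_0)$, that is, $b\ge0$. Since $U$ is even, $\{U^a\le e^r\}$ is an intersection of slabs
$$
\{z:\ |\xi\cdot z|\le e^{r/a}-b\},\qquad b\ge0 .
$$
The half-width $e^{r/a}-b$ is a log-concave function of $r$ on the interval where it is nonnegative.

Set $C(r)=\bigcap_i\{\phi_i\le e^{r_i}\}$, and suppose that $C(r)$ and $C(r')$ have positive volume. The set that (B) associates with them lies in each slab defining $C((1-\lambda)r+\lambda r')$. Hence $r\mapsto|C(r)|$ is log-concave. Finally, with the log-concave function $\gamma(s)=\exp(s-e^s)$,
$$
\exp(-e^\ell\phi)=\int_\R\chi_{\{\phi\le e^r\}}\,\gamma(r+\ell)\,dr,\qquad J(\theta)=\int|C(r)|\prod_i\gamma\big(r_i+\ell_i(\theta)\big)\,dr .
$$
The conclusion follows from (A).
\end{proof}

Let $\tau_R(v)$ be the largest length of an edge in the ball of radius $R\ge1$ about $v$.

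\begin{lemma}\label{moments}
For each $k\ge1$ there is $\kappa_k>0$ such that, under $\mu_{\Gamma,t}$,
$$
\E\big(|x_v-x_w|^2/t_{vw}\big)^k\le C_k,\qquad\E|x_v|^k\le C_{k,R}\big(\tau_R(v)^{-k}+\tau_R(v)^{\kappa_k}\big).
$$
The constants do not depend on $\Gamma$ or $t$.
\end{lemma}

\begin{proof}
Fix $e=vw$ and let $F=\W_{t_e}-\W_{t_e}(0,0)$, an even, convex, nonnegative function on $\R^{2N}$. The density of $x_e$ is $e^{-F}m$, where $m$ is even and, by (A), log-concave. Along each ray from the origin, $m$ is nonincreasing, $F$ is nondecreasing and $F(r)/2\ge F(r/2)$. By Chebyshev's association inequality, the conditional mean of $e^{F/2}$ on the ray is at most
$$
\int_0^\infty r^{2N-1}e^{-F(r)/2}dr\Big/\int_0^\infty r^{2N-1}e^{-F(r)}dr\le4^N .
$$
So $F(x_e)$ has uniformly bounded moments.

Since $\U_t$ is even and convex, $|x_v-x_w|^2\le4t_eF$. By Lemma \ref{kernel}(a),(b), also $ct_e|x_v+x_w|\le F+C(1+t_e)^{\kappa+3}$. Apply the second bound to the longest edge in the ball, and the first along a path leading to that edge.
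\end{proof}

\subsection{Uniqueness}

Let $u,u'$ be two solutions, and let $(t,t')$ be an invariant coupling of their lengths. Write $\theta=\log t$ and $\theta'=\log t'$. Given $(t,t')$, choose $x$ and $x'$ independently. The family $x$ has the conditional law, given $t$, of the positions of $u$. The family $x'$ has the conditional law, given $t'$, of the positions of $u'$. Then $x$ and $x'$ are Gibbs fields over $(t,t')$, for the lengths $t$ and $t'$ respectively. Put
$$
Y_e=\frac{\partial}{\partial\theta_e}\W_{t_e}(x_e),\qquad Y'_e=\frac{\partial}{\partial\theta'_e}\W_{t'_e}(x'_e).
$$
By Lemma \ref{kernel}(a),
\begin{equation}\label{Y}
|Y_e|\le|x_v-x_w|^2/t_e+C(1+t_e+|x_v|+|x_w|)^\kappa .
\end{equation}
Thus $Y_e$, $Y'_e$, $\theta_e$ and $\theta'_e$ have all moments.

\begin{proposition}\label{mono}
$\E\big[(Y_e-Y'_e)(\theta_e-\theta'_e)\big]\ge c_0\,\E\big[(t_e-t'_e)(\theta_e-\theta'_e)\big]$.
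\end{proposition}

\begin{proof}
By (C), $(T,t,t')$ is the local limit of finite marked graphs $\Gamma_j$. After deleting a vanishing fraction of edges and vertices, we may assume that they are simple, with all degrees between $1$ and $d$.

We first arrange uniform moment bounds. By Lemma \ref{field}(c),(d), the variables
$$
\tau_{k+1}(o)^{-k}+\tau_{k+1}(o)^{\kappa_k},\qquad t_e^k,\qquad|\theta_e|^k
$$
are integrable for every $k$, and so are their primed versions. If we truncate $\theta$ and $\theta'$ at $\pm M$, they become bounded continuous local functions whose expectations are bounded independently of $M$. So we truncate the marks of $\Gamma_j$ at $\pm M_j$, with $M_j\to\infty$ slowly enough. The local limit is unchanged, and for each $k$ the averages of these quantities over $\Gamma_j$ stay bounded.

Now choose positions $x^j$ on $\Gamma_j$ with law $\mu_{\Gamma_j,t}$. By Lemma \ref{moments}, all moments of $|x^j_v|$ and $|x^j_v-x^j_w|^2/t_{vw}$, averaged over the graph, are bounded. Hence every subsequence has a further subsequence along which $(\Gamma_j,t,t',x^j)$ has a local limit $(T,t,t',\hat x)$. This limit is invariant by (C), and has the required moments by Fatou's lemma.

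Under $\mu_{\Gamma_j,t}$, the conditional density of one position is the one in Lemma \ref{field}(a). It depends continuously on the adjacent marks, so this property passes to the limit. Thus $\hat x$ is a Gibbs field over $(t,t')$. By Proposition \ref{gibbs}, $(t,t',\hat x)$ has the law of $(t,t',x)$.

Differentiation under the integral sign gives
$$
\partial_{\theta_e}\Psi_{\Gamma_j}(\theta)=\E\big[\partial_{\theta_e}\W_{t_e}(x^j_e)\big]-c_0t_e .
$$
By \eqref{Y} and the moment bounds we have uniform integrability. Therefore the average of $\partial_{\theta_e}\Psi_{\Gamma_j}(\theta)\,(\theta_e-\theta'_e)$ over the edges of $\Gamma_j$ tends to $\E[(Y_e-c_0t_e)(\theta_e-\theta'_e)]$. The same holds with the roles of $t$ and $t'$ exchanged. It remains to pass to the limit in
$$
\big\langle\nabla\Psi_{\Gamma_j}(\theta)-\nabla\Psi_{\Gamma_j}(\theta'),\,\theta-\theta'\big\rangle\ge0,
$$
which holds by Lemma \ref{convex}.
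\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Among the invariant couplings of the lengths of $u$ and $u'$, choose one that minimizes $\E|\theta_e-\theta'_e|^2$. It exists by weak compactness. Choose $x,x'$ as above and freeze them. On every edge run
$$
d\theta_e=(1-Y_e)\,ds+\sqrt2\,dB_e,\qquad d\theta'_e=(1-Y'_e)\,ds+\sqrt2\,dB_e,
$$
with independent Brownian motions $B_e$.

The first diffusion is reversible for the density $\theta\mapsto e^\theta K_{e^\theta}(x_e)$, which is almost surely integrable. The reciprocal of this density is therefore not integrable at either end of $\R$, so the diffusion does not explode. By Lemma \ref{field}(b), the dynamics preserves the law of $(t,x)$. In the same way it preserves the law of $(t',x')$. So at every time the two families of lengths form an invariant coupling of the original laws.

By minimality and \eqref{sync}, $\E[(Y_e-Y'_e)(\theta_e-\theta'_e)]\le0$. Since $c_0>0$, Proposition \ref{mono} forces $t=t'$ almost surely. By Proposition \ref{gibbs}, $x$ and $x'$ then have the same law. Hence $u'=cu$ for a constant $c>0$, and the equation gives $c=1$. Existence for subcritical $p$ is proved in \cite{Rab}.
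\end{proof}

\section{Classification for the $1$-Laplace operator}

We write $n=N-1$ and $\|\cdot\|=\|\cdot\|_1$, and we denote perimeter by $P$. By homogeneity, \eqref{sol} is equivalent to
\begin{equation}\label{sol2}
\|u\|=\int f(u)u\,dx\qquad\mbox{and}\qquad\|w\|\ge\int f(u)w\,dx\quad\mbox{for all admissible }w .
\end{equation}
We first show why stationarity is needed.

\begin{proposition}\label{flex}
If $V\in L^\infty_{loc}$ and $\inf V>0$, then every ball $B$ supports a nontrivial nonnegative solution of $(P)_1$.
\end{proposition}

\begin{proof}
Let $E\subset B$ minimize $\|\chi_E\|/|E|$, and let $\Lambda$ be the minimum. Intersection with $B$ does not increase perimeter. So the coarea formula gives $\|w\|\ge\Lambda\int_B|w|\ge\Lambda\int_Ew$. Thus $u=f^{-1}(\Lambda)\chi_E$ satisfies \eqref{sol2}.
\end{proof}

\subsection{The equation of the level sets}

Assume $(V_3)$, and let $u\ge0$ be a nontrivial stationary solution. Put $E_t=\{u>t\}$ and
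$$
\mathcal E(F)=P(F)+\int_F\big(V-f(u)\big)dx .
$$
By \eqref{sol2} and the coarea formula, $\mathcal E\ge0$ and $\mathcal E(E_t)=0$ for almost every $t>0$. We consider only such levels.

The isoperimetric and H\"older inequalities give
$$
c|E_t|^{n/N}\le P(E_t)\le|f(u)|_{L^N(E_t)}|E_t|^{n/N}.
$$
Since $u\in L^{1^*}$ and $(q-1)N<1^*$, the set $E_t$ is null for large $t$. So $u$ is bounded. Comparing $E_t$ with $E_t\setminus B_r(x)$ gives the usual lower density estimate, so each $E_t$ is bounded. Hence $f(u)<V$ almost everywhere outside some ball $B_L(0)$. Comparing $E_t$ with $E_t\cap B_L(0)$ shows that all the sets $E_t$ lie in this ball.

Thus each $E_t$ is an almost minimizer of perimeter, and we take its open representative. By the regularity theory \cite[Part III]{Mag}, it satisfies two-sided density estimates. Its boundary is a $C^1$ hypersurface outside a compact singular set of dimension at most $N-8$. Its distributional mean curvature $H_t$, the sum of the principal curvatures, is bounded uniformly in $t$. So the regular part is locally a $W^{2,r}$ graph for all $r<\infty$, and hence is $C^{1,\alpha}$ for all $\alpha<1$.

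Let $m$ be the measure $dt\otimes\mathcal H^n|_{\partial E_t}$ on pairs $(t,x)$. We use the fine structure of $BV$ functions \cite[Chapter 3]{AFP}.
\begin{itemize}
\item The $x$-marginal of $m$ is $|Du|$, and the outer normal $\nu$ of $E_t$ at $x$ depends only on $x$.
\item Given $x$, the level $t$ is uniform on the interval $[u^-(x),u^+(x)]$ between the approximate lower and upper limits. Outside the jump set this interval is a point.
\end{itemize}
The second derivatives of two $W^{2,r}$ graphs agree almost everywhere on their contact set. So $H_t(x)$ also depends only on $x$, up to an $m$-null set.

Since $I_1(u)=\int_0^\infty\big[P(E_t)+\int_{E_t}(V-f(t))\big]dt$, stationarity means that $\int(H_t+V-f(t))\,\xi\cdot\nu\,dm=0$ for all $\xi$. Therefore
\begin{equation}\label{EL}
H_t(x)+V(x)=\bar f(x)\qquad m\mbox{-almost everywhere},
\end{equation}
where $\bar f(x)$ is the mean of $f$ over $[u^-(x),u^+(x)]$.

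\subsection{An inequality for the torsion function}

\begin{lemma}\label{HS}
Let $E$ be one of the sets $E_t$, with mean curvature $H$, and let $\psi\in H^1_0(E)$ solve $\Delta\psi=N$. Then $\psi_\nu>0$ on the regular boundary, and
\begin{equation}\label{green}
\int_{\partial E}g\,\psi_\nu=\int_E(Ng+\nabla g\cdot\nabla\psi)\quad\mbox{for }g\in C^1(\R^N).
\end{equation}
Moreover $\int_{\partial E}H\psi_\nu\le nP(E)$. If equality holds, $E$ is a finite union of balls with disjoint closures.
\end{lemma}

\begin{proof}
The function $\psi$ is negative in $E$ and of class $C^{1,\alpha}$ up to the regular boundary, for all $\alpha<1$. There $\psi_\nu>0$ by Hopf's lemma. Choose smooth cutoffs $0\le\eta_j\le1$ that vanish near the singular set and tend to $1$ off it, with $\nabla\eta_j\to0$ in $L^4$. Testing the equation with $\eta_j$ shows that $\psi_\nu$ is integrable. Testing it with $\eta_jg$ gives \eqref{green}.

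Put $R=(|\nabla\psi|^2-2\psi)^{1/2}\in L^2(E)$ and $M=D^2\psi-\mathrm{Id}$. Then $R\nabla R=M\nabla\psi$ and $\frac12\Delta R^2=|M|^2$. Since $M$ is trace free and $|\nabla\psi|\le R$, we have $|\nabla R|^2\le\frac nN|M|^2$. Hence
$$
\Delta R=\frac{|M|^2-|\nabla R|^2}{R}\ge\frac{|M|^2}{NR}.
$$
Fix $\eta=\eta_j$. For small $\delta>0$, the set $\Sigma_\delta=\{\psi=-\delta\}$ is smooth on the support of $\eta$. If $H^\delta$ is its mean curvature, then
$$
\partial_\nu R=\frac{|\nabla\psi|}{R}(\psi_{\nu\nu}-1)=\frac{|\nabla\psi|}{R}\big(n-H^\delta|\nabla\psi|\big)\quad\mbox{on }\Sigma_\delta .
$$
The divergence theorem and Young's inequality give
$$
\int_{\Sigma_\delta}\eta^2\frac{|\nabla\psi|}{R}\big(n-H^\delta|\nabla\psi|\big)\ge\int_{\{\psi<-\delta\}}\frac{\eta^2|M|^2}{2NR}-2N\int_ER|\nabla\eta|^2 .
$$

In local graph coordinates, $H^\delta$ is the divergence of a smooth function of the gradient of the graph. As $\delta\to0$, this function and the factor multiplying $H^\delta$ converge in $C^{3/4}$, and hence locally in $H^{1/2}$. So the left side tends to $\int_{\partial E}\eta^2(n-H\psi_\nu)$. Letting $j\to\infty$, we obtain
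$$
nP(E)-\int_{\partial E}H\psi_\nu\ge\int_E\frac{|M|^2}{2NR}.
$$
If the left side vanishes, then $\psi=(|x-c|^2-r^2)/2$ on each component of $E$. As $\psi$ vanishes on the regular boundary, that component is the ball $B_r(c)$. The density estimates exclude tangent balls. The balls are finite in number because $H=n/r$ is bounded.
\end{proof}

\subsection{Proof of Theorem \ref{T3}}

{\it Step 1: the level sets are unions of balls.} Let $\psi_t$ be the function of Lemma \ref{HS} for $E_t$. Put
$$
h_t=|x|^2/2-\psi_t\ \mbox{ in }E_t,\qquad\phi_t=\partial_\nu\psi_t-x\cdot\nu\ \mbox{ on }\partial E_t .
$$
The function $h_t$ is harmonic and positive. By \eqref{green}, $\int_{\partial E_t}\phi_t=0$ and $\int_{\partial E_t}|\phi_t|\le N|E_t|+LP(E_t)$. So $\phi_t(x)$ is $m$-integrable. Since $\int_{\partial E_t}H_t\,x\cdot\nu=nP(E_t)$, Lemma \ref{HS} gives
\begin{equation}\label{i1}
\int_{\partial E_t}H_t\phi_t\le0 .
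\end{equation}
As $G(h_t)-V\in H^1_0(E_t)$, identity \eqref{green} also gives
\begin{equation}\label{i2}
\int_{\partial E_t}V\phi_t=-\int_{E_t}\nabla V\cdot\nabla h_t=-\int_{E_t}G'(h_t)|\nabla h_t|^2\le0 .
\end{equation}

If $s<t$, then $E_t\subset E_s$ and $\psi_s\le\psi_t$ in $E_t$. So $\phi_t\le\phi_s$ at common regular boundary points. For fixed $x$, both $\phi_t(x)$ and $\bar f(x)-f(t)$ are therefore nonincreasing on $[u^-(x),u^+(x)]$, and the second has mean zero. By \eqref{EL} and Chebyshev's inequality,
$$
\int(H_t+V)\phi_t\,dm=\int(H_t+V-f(t))\phi_t\,dm=\int(\bar f-f(t))\phi_t\,dm\ge0 .
$$
Hence \eqref{i1} and \eqref{i2} are equalities for almost every $t$. For such $t$, the set $E_t$ is a finite union of balls with disjoint closures. On each ball, $\nabla h_t$ equals the centre. In case (a), equality in \eqref{i2} shows that a nonempty $E_t$ is a single ball centred at $0$. Call $t$ \emph{good} if this description holds and \eqref{EL} holds almost everywhere on $\partial E_t$.

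\medskip
{\it Step 2: there is only one level.} Let $t_0=f^{-1}(V(0))$, and let $t<s<t_0$ be good. On the boundary of a ball of $E_t$ with radius $\rho$, we have $\bar f=n/\rho+V>V(0)$ almost everywhere. So $u^+>t_0$ there, and this sphere is also part of $\partial E_s$. Hence $E_s=E_t$, and $\{u>0\}$ is itself a finite union of balls with disjoint closures.

Let $B$ be one of these balls, with radius $\rho$. In case (b) we may translate its centre to $0$. On $\partial B$ we have $u^-=0$. By \eqref{EL}, $u^+$ equals almost everywhere the constant $\beta$ given by
\begin{equation}\label{a1}
\beta^{q-1}/q=n/\rho+V(\rho).
\end{equation}
So $B$ is one of the balls of $E_s$ for every good $s<\beta$, and $u\ge\beta$ in $B$.

The functional $\mathcal E$ is nonnegative and additive over separated sets, so $\mathcal E(E_t\cap B)=0$ for almost every $t$. Denoting means over $B$ by a bar, we get
\begin{equation}\label{a2}
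N/\rho+\overline V=\overline{u^{q-1}},\qquad\|u\chi_B\|=\int_Bu^q .
\end{equation}
Now apply stationarity with a field $\xi$ that equals $x$ near $\overline B$ and vanishes near the other balls. This gives
$$
n\int|D(u\chi_B)|+\int_B(NV+x\cdot\nabla V)u=\frac Nq\int_Bu^q .
$$
Together with the second identity in \eqref{a2}, it yields
$$
\int_Bu\,\Theta=0,\qquad\Theta:=\Big(\frac Nq-n\Big)u^{q-1}-V-x\cdot\nabla V .
$$
The divergence theorem gives $\overline{V+x\cdot\nabla V}=NV(\rho)-n\overline V$. So, by \eqref{a1} and \eqref{a2},
$$
\overline\Theta=\frac Nq\big(\overline{u^{q-1}}-\beta^{q-1}\big)\ge0 .
$$
Recall that $N/q>n$. In case (a), both $u$ and $\Theta$ are radially nonincreasing, by $(V_3)$. In case (b), $\Theta$ is an increasing function of $u$. In either case Chebyshev's inequality gives $0=\overline{u\Theta}\ge\overline u\,\overline\Theta$. Thus $\overline\Theta=0$, so $u=\beta$ in $B$, and \eqref{rb} holds.

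\medskip
{\it Step 3: the profile.} Eliminating $\beta$ from \eqref{rb} gives
$$
\rho\Big((q-1)V(\rho)+\frac1N\,\overline{x\cdot\nabla V}\Big)=N-nq .
$$
By $(V_3)$, the left side increases strictly from $0$ to $\infty$. So $(\rho,\beta)$ exists and is unique.

It remains to check that $u=\beta\chi_{B_\rho(0)}$ is a stationary solution. Its inner variations vanish by \eqref{a1}. Define $z=\zeta(|x|)\,x/|x|$, where
$$
\zeta(r)=\frac rN\big(\beta^{q-1}-\overline V(r)\big)\ \mbox{ for }r\le\rho,\qquad\zeta(r)=(\rho/r)^n\ \mbox{ for }r\ge\rho .
$$
By \eqref{rb}, $\zeta$ is continuous and $\zeta(\rho)=1$. For $r<\rho$, $N\zeta'(r)$ equals $\beta^{q-1}$ minus the mean of $V+x\cdot\nabla V$ over $B_r(0)$. This mean is at most its value at $r=\rho$, which is $(N/q-n)\beta^{q-1}<\beta^{q-1}$. So $\zeta$ increases on $[0,\rho]$, and $|z|\le1$.

Moreover $\operatorname{div}z=(\beta^{q-1}-V)\chi_{B_\rho(0)}$. Therefore
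$$
\|w\|\ge\int w\operatorname{div}z+\int V|w|\ge\beta^{q-1}\int_{B_\rho(0)}w,
$$
with equality for $w=u$. This is \eqref{sol2}, and the proof is complete. \qed

\end{document}
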